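\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\bf #1}}

\begin{document}

\title[Critical amplitudes and soliton resolution for the PKS system]{Critical amplitudes and soliton resolution for the Patlak--Keller--Segel system with Couette flow on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Couette flow $(Ay,0)$ of large amplitude is known to prevent blow-up in the Patlak--Keller--Segel system on $\R^2$. We classify all global solutions, for every $A>0$ and every mass $M$, with no symmetry or moment assumption. Each of them is asymptotic in $L^1$ to a multiple of the Kolmogorov kernel plus $N\ge0$ stationary bubbles of mass $8\pi$, where $8\pi N<M$. If $N=0$, the maximal density decays like $t^{-2}$. If $N\ge1$, the bubbles move apart and shrink at one universal rate, and $\|n(t)\|_{L^\infty}\sim C_*A^3t^2/(M-8\pi N)$ with an absolute constant $C_*$. We also prove that every datum with $M>8\pi$ has a least amplitude for which the solution is global. At this amplitude, and at every transition between finite-time blow-up and decay, the solution blows up in infinite time according to the $t^2$ law.
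\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the parabolic-elliptic Patlak--Keller--Segel (PKS) system carried by the Couette flow $u=(Ay,0)$, $A\ge0$, on $\R^2$:
\begin{equation}\label{eq:main}
\left\{\begin{array}{l}
\pt n+Ay\,\partial_xn=\Delta n-\nabla\cdot(n\nabla c),\\[1mm]
\nabla c=K*n,\qquad K(z)=-\dfrac{z}{2\pi|z|^2},\qquad z=(x,y).
\end{array}\right.
\end{equation}
Here $n$ is the cell density and $c$, which solves $-\Delta c=n$, is the chemical signal. Throughout,
$$
n|_{t=0}=n_{\rm in}\in L^1\cap L^\infty(\R^2),\qquad n_{\rm in}\ge0,\qquad M:=\int n_{\rm in}>0 .
$$

\subsection{Developments}
The model goes back to Patlak \cite{P} and Keller--Segel \cite{KS}. Two regimes are well understood.

{\bf Without a flow.}
For $A=0$ the solution is global exactly when $M\le8\pi$; see Blanchet--Dolbeault--Perthame \cite{BDP} and Wei \cite{Wei}. If $M=8\pi$ and the second moment is finite, it concentrates in infinite time (Blanchet--Carrillo--Masmoudi \cite{BCM}). Solutions of this kind with $\|n(t)\|_{L^\infty}\asymp\log t$ were constructed by Ghoul--Masmoudi \cite{GM} and D\'avila--del Pino--Dolbeault--Musso--Wei \cite{DDDMW}. Buseghin--Collot \cite{BC1} recently proved that this rate is universal at mass $8\pi$ with finite second moment, which completed the radial classification \cite{BC2}. In bounded domains, quantization of the concentrating mass is due to Senba and Suzuki; see \cite{Su}.

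{\bf With a strong flow.}
Kiselev--Xu \cite{KX} showed that mixing can prevent blow-up at any mass. Shear flows were treated by Bedrossian--He \cite{BH}, a straining flow by He--Tadmor \cite{HT}, and the coupling with the Navier--Stokes equations by Zeng--Zhang--Zi \cite{ZZZ} and Cui--Wang--Wang--Wei \cite{CWWW}. For Couette flow in the whole space, Deng--Shi--Wang \cite{DSW} obtained global solutions in $\R^3$. In $\R^2$, Chen--Wang--Yang \cite{CWY} proved that \eqref{eq:main} is globally solvable when $A>C(\|n_{\rm in}\|_Y^2+1)^{9/2}$, for an anisotropic Sobolev norm $Y$ and an explicit $C$. Later work covers volume-filling models \cite{CWYZ}, the fully parabolic system \cite{CCWZ} and stochastic Couette flows \cite{KT}. For drifts in $L^\infty_tH^1$ of any size, Wang--Wei--Zhang \cite{WWZ} proved global existence if $M\le8\pi$.

Above the mass $8\pi$, these results require the flow to be strong compared with the data. Whether the amplitude has a critical value was left open in \cite[Remark 1.2]{CWY}. This leads to the question studied here:
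\begin{center}
\textit{What separates blow-up from its suppression,\\ and how do global solutions behave when the flow is not strong?}
\end{center}

\subsection{Dispersion and concentration mechanisms}\label{sec:mech}
The fundamental solution of $\pt+Ay\partial_x-\Delta$ is the Kolmogorov kernel
\begin{equation}\label{eq:Gamma}
\Gamma_A(t,z)=\frac1{4\pi t\sqrt{1+A^2t^2/12}}\exp\Big(-\frac{y^2}{4t}-\frac{(x-Aty/2)^2}{4t(1+A^2t^2/12)}\Big).
\end{equation}
It also describes the vorticity of large perturbations of Couette flow at large times (Liu--Zhang--Zhao \cite{LZZ}). For $A>0$ its maximum is asymptotic to $\sqrt3/(2\pi At^2)$, which is integrable at infinity. Thus the shear makes planar diffusion transient: a cell that has left a cluster has a definite chance of never returning.

At small scales the shear is negligible, and the relevant objects are the steady states of the system without flow,
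$$
U_\lambda(z)=\frac{8\lambda^2}{(\lambda^2+r^2)^2},\qquad r=|z|,\qquad \int U_\lambda=8\pi .
$$
Far from its core such a bubble attracts like a point mass, and the flow deforms its tail $8\lambda^2r^{-4}$. For $A=1$ the deformed tail is $8\lambda^2G$, where
\begin{equation}\label{eq:G}
\left\{\begin{array}{l}
\mathcal LG:=\Delta G+\frac4r\partial_rG-y\,\partial_xG=0\quad\text{in }\R^2\setminus\{0\},\\[1mm]
G=r^{-4}+O(r^{-3})\ \text{ as }r\to0,\qquad G\to0\ \text{ as }r\to\infty .
\end{array}\right.
\end{equation}
We shall see that \eqref{eq:G} has exactly one solution, and that its outward flux
\begin{equation}\label{eq:J}
J:=\int_{|z|=1}\big(-\partial_rG-4G+xy\,G\big)\,d\ell
\end{equation}
is positive. So $J$ is an absolute constant.

Heuristically, the bubble loses mass at the rate $8J\lambda^2$, and gains mass at the rate $8\pi\rho$ from an ambient density $\rho$. A net gain makes it collapse and a net loss dissolves it. It can live forever only if $J\lambda^2\approx\pi\rho$. The ambient density is that of the dispersed mass, so $\rho\asymp t^{-2}$ and $\lambda\asymp t^{-1}$.

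\subsection{Main results}
Our first theorem says that these two mechanisms account for every global solution.

\begin{Thm}\label{thm:1}
Let $A>0$ and let $n$ be a global solution of \eqref{eq:main}. There are an integer $N\ge0$ with $8\pi N<M$ and curves $\xi_j(t)=(x_j(t),y_j(t))$, $1\le j\le N$, such that
\begin{equation}\label{eq:res}
\lim_{t\to\infty}\Big\|n(t)-(M-8\pi N)\Gamma_A(t)-\sum_{j=1}^NU_{\lambda(t)}(\cdot-\xi_j(t))\Big\|_{L^1}=0,
\end{equation}
where
$$
\lambda(t)=\Big(\frac{\sqrt3\,(M-8\pi N)}{2JA^3}\Big)^{1/2}\,\frac1t .
$$
Each height $y_j(t)$ has a finite limit $y_j^\infty$, one has $x_j(t)/t\to Ay_j^\infty$, and $|\xi_i(t)-\xi_j(t)|\to\infty$ for $i\ne j$. Moreover, as $t\to\infty$,
\begin{equation}\label{eq:rates}
\|n(t)\|_{L^\infty}\sim\frac{\sqrt3\,M}{2\pi A}\,t^{-2}\quad\text{if }N=0,\qquad
\|n(t)\|_{L^\infty}\sim\frac{16JA^3}{\sqrt3\,(M-8\pi N)}\,t^2\quad\text{if }N\ge1 .
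\end{equation}
\end{Thm}

Now fix $n_{\rm in}$ and divide the amplitudes $A\in[0,\infty)$ into three sets:
\begin{gather*}
\mathcal B=\{A:\ n\text{ blows up in finite time}\},\qquad \mathcal D=\{A:\ n\text{ is global and bounded}\},\\
\mathcal C=\{A:\ n\text{ is global and unbounded}\}.
\end{gather*}
For $A>0$, the sets $\mathcal D$ and $\mathcal C$ correspond to $N=0$ and $N\ge1$. We call the elements of $\mathcal C$ critical amplitudes.

\begin{Thm}\label{thm:2}
\begin{itemize}
\item {\bf Case of $M\le8\pi$:} every $A>0$ belongs to $\mathcal D$.
\item {\bf Case of $M>8\pi$:} $\mathcal B$ and $\mathcal D$ are open in $[0,\infty)$, and $\mathcal C$ is a nonempty compact subset of $(0,\infty)$. With $A_-=\min\mathcal C$ and $A_+=\max\mathcal C$, the solution blows up in finite time for $A<A_-$, decays like $t^{-2}$ for $A>A_+$, and grows like $t^2$ for $A=A_\pm$.
\end{itemize}
\end{Thm}

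\begin{Rem}
For $A>0$ there are therefore no steady or time-periodic solutions with finite positive mass. Infinite-time blow-up, which requires $M=8\pi$ when $A=0$, is impossible at that mass when $A>0$. It occurs instead for every datum of larger mass, at a suitable amplitude. Its rate depends on the datum only through the dispersed mass, whereas for $A=0$ the rate depends on the second moment \cite{BC1}.
\end{Rem}

\begin{Rem}
We do not prove that $A_-=A_+$; we know of no monotonicity in $A$. If $8\pi<M\le16\pi$, then $N=1$ at each critical amplitude. We do not construct solutions with $N\ge2$. Chemical degradation and the coupling to the fluid, both considered in \cite{CWY}, are not treated here.
\end{Rem}

\begin{Rem}
With a flow the free energy is not monotone and the second moment is not explicit, and the analysis of \cite{BC1} rests on these two facts. We replace them with three tools: a space-time estimate for arbitrary global solutions (Lemma \ref{lem:mor}); a rigidity lemma saying that in a limit of solutions a mass $8\pi$ cannot coexist with diffuse mass (Lemma \ref{lem:rigid}); and a Volterra equation which determines the size of a bubble without spectral analysis (Section \ref{sec:volterra}).

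Several ideas are borrowed. The symmetrized weak formulation and its scaling limits are used as in \cite{Su}. The backward Gaussian test function is from \cite{Wei}, and the weight $(1-r^2)_+^2$ is classical in local blow-up criteria; see \cite{BCKZ}. The selection of almost maximal points follows \cite{PQS}. Bubbles are identified through vanishing dissipation, as in \cite{BC1}. A related nonlocal equation for the scale appears in \cite{DDDMW}.
\end{Rem}

\subsection{Some notations and outlines}
\noindent{\bf Notations}:
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\R^2)$, $B_R=B(0,R)$, and $b=K*n$, so that $\nabla\cdot b=-n$. We write $\Gamma=\Gamma_1$.
\item In double integrals a prime denotes evaluation at the second variable $z'$. A dot denotes $d/dt$.
\item From Section \ref{sec:red} on, constants may depend on the solution, but not on time or on the index of a sequence. Subsequences are not relabeled.
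\item Interior estimates, the Harnack inequality and maximum principles for linear parabolic equations with bounded coefficients \cite{Li} are used freely.
\end{itemize}
\noindent{\bf Outlines}: Section \ref{sec:2} collects general estimates and deduces the theorems from three propositions. These are proved in Sections \ref{sec:3}, \ref{sec:4} and \ref{sec:5}. Appendix \ref{app} contains auxiliary facts.

\section{Preliminaries and proofs of the main theorems}\label{sec:2}

\subsection{Linear estimates and local theory}
The solution operator $S(t)$ of $\pt+u\cdot\nabla-\Delta$ has the kernel $\Gamma_A(t,z-z'-tu(z'))$. By \eqref{eq:Gamma}, the $z'$-gradient of this kernel is bounded by $Ct^{-1/2}$ times the Gaussian with doubled covariance. Hence, for $A\in\R$ and $1\le p\le q\le\infty$,
\begin{equation}\label{eq:S}
\|S(t)f\|_q+t^{1/2}\|S(t)\nabla f\|_q\le C\big(t(1+|A|t)\big)^{\frac1q-\frac1p}\|f\|_p .
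\end{equation}
For $A=1$ and $\frac1p-\frac1q=\frac13$, the norm of $S(t)\nabla$ is at most a multiple of
$$
\kappa(t):=t^{-5/6}(1+t)^{-1/3}\in L^1(0,\infty).
$$

The usual contraction argument in $L^1\cap L^3$, based on \eqref{eq:S}, gives a unique maximal mild solution on $[0,T(A))$, bounded on compact time intervals. It has mass $M$. For $t>0$ it is smooth, positive, and tends to zero at spatial infinity. If $T(A)<\infty$, it is unbounded as $t\to T(A)$. The function $T$ is lower semicontinuous, and $n(t)\in L^1\cap L^\infty$ depends continuously on $A$ for $0<t<T(A)$.

The scaling $n\mapsto R^2n(R^2t,Rz)$ changes $A$ into $R^2A$. The equation is also invariant under $n\mapsto n(t_0+t,z_0+tu(z_0)+z)$, which we call \emph{recentering at $(t_0,z_0)$}. For $\phi\in C^{1,1}_c(\R^2)$,
\begin{equation}\label{eq:weak}
\frac d{dt}\int\phi n=\int(\Delta\phi+u\cdot\nabla\phi)n-\frac1{4\pi}\iint H_\phi\,nn',\qquad
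H_\phi=\frac{(z-z')\cdot(\nabla\phi-\nabla\phi')}{|z-z'|^2}.
\end{equation}
Note that $|H_\phi|\le\|\nabla^2\phi\|_\infty$, and that
\begin{equation}\label{eq:H}
H_\phi=\frac{p+p'}2+\frac{(r^2-r'^2)(p-p')}{2|z-z'|^2}\qquad\text{if }\nabla\phi(z)=p(z)z\text{ with $p$ scalar}.
\end{equation}

\begin{Lem}\label{lem:small}
There is $c_0>0$ such that, if $M^5\|n(t_0)\|_\infty<c_0A$ for some $t_0$, then $n$ is global and bounded.
\end{Lem}
\begin{proof}
Scale to $A=1$. By the Hardy--Littlewood--Sobolev inequality, $\|b\|_3\le CM^{5/6}\|n\|_\infty^{1/6}$. Duhamel's formula shows that $X(t)=\sup_{[t_0,t]}\|n\|_\infty$ satisfies $X\le\|n(t_0)\|_\infty+C\|\kappa\|_{L^1}M^{5/6}X^{7/6}$. By continuity $X\le2\|n(t_0)\|_\infty$.
\end{proof}

\subsection{Space-time estimate}
Transience enters through the following observation.

\begin{Lem}\label{lem:level}
Let $A=\pm1$ and $v(t)=\int_0^tS(t-s)(\nabla\cdot h+\sigma)(s)\,ds$. Suppose that $\|h(s)\|_{L^1+L^3}\le C_0$ and that the measure $\sigma(s)$ has total variation at most $C_0$, for all $s$. Then $|\{|v(t)|>1/4\}|\le V(C_0)$ for all $t$.
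\end{Lem}
\begin{proof}
By \eqref{eq:S}, the part of the integral with $t-s\ge T_0\ge1$ is at most $CC_0T_0^{-1/6}$ in $L^\infty$. Choose $T_0$ to make this less than $1/8$. The remaining part is at most $CC_0T_0$ in $L^1+L^3$, and Chebyshev's inequality applies.
\end{proof}

\begin{Lem}\label{lem:mor}
Let $A=1$ and let $n$ be global. There is $V=V(M)$ such that the level $n^\sharp(t):=\max\{l:\ |\{n(t)\ge l\}|\ge V\}$ satisfies
\begin{equation}\label{eq:mor}
\int_0^\infty n^\sharp(t)\,dt\le4M .
\end{equation}
Moreover, for every $V_1<\infty$,
\begin{equation}\label{eq:escape}
\inf\Big\{\int_{\R^2\setminus E}n(T):\ T\ge1,\ |E|\le V_1\Big\}>0 .
\end{equation}
\end{Lem}
\begin{proof}
Let $\omega\ge0$ be bounded with $\|\omega(t)\|_1\le1$. Solve backward on $[0,T]$
$$
-\pt\psi=\Delta\psi+(u+b)\cdot\nabla\psi+\omega(1-\psi),\qquad \psi(T)=\mathbf 1_E .
$$
Then $0\le\psi\le1$ and
\begin{equation}\label{eq:dual}
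\frac d{dt}\int(1-\psi)n=\int\omega(1-\psi)n .
\end{equation}
We have $b\cdot\nabla\psi=\nabla\cdot(b\psi)+n\psi$. Since $K\in L^1+L^3$, we get $\|b\psi\|_{L^1+L^3}\le CM$ and $\|n\psi+\omega(1-\psi)\|_1\le M+1$, however concentrated $n$ may be. Lemma \ref{lem:level}, with time reversed, gives
$$
|\{\psi(t)>1/2\}|\le V_0(M)+4|E|,\qquad 0\le t\le T .
$$
Take $V=2V_0$, $E=\emptyset$ and $\omega=\mathbf 1_{E_t}/|E_t|$ with $E_t=\{n(t)\ge n^\sharp(t)\}$. Then $\psi\le1/2$ on at least half of $E_t$, so the right side of \eqref{eq:dual} is at least $n^\sharp/4$. This proves \eqref{eq:mor}. With $\omega=0$, \eqref{eq:dual} gives $\int_{\R^2\setminus E}n(T)\ge\frac12\int_{\{\psi(1)\le1/2\}}n(1)$. Since $n(1)>0$ everywhere, \eqref{eq:escape} follows.
\end{proof}

\subsection{Limits of solutions}\label{sec:lim}
The next regularity criterion is of a known type. We prove it in Appendix \ref{app}.

\begin{Lem}\label{lem:reg}
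Let $n$ be a solution of mass at most $M$, and let $AR^2\le1$. If $\int_{B_R}n(t)\le8\pi-\delta$ for $-R^2\le t\le0$, where $\delta>0$, then $n\le C(M,\delta)R^{-2}$ on $[-R^2/4,0]\times B_{R/2}$.
\end{Lem}

Let $n_k$ be solutions with masses at most $M$ and convergent amplitudes $A_k$, defined on time intervals that exhaust an open interval $\mathcal I$. By \eqref{eq:weak}, the functions $t\mapsto\int\phi n_k$ are uniformly Lipschitz. So a subsequence converges vaguely, locally uniformly in $t$, to a vaguely continuous family of measures $\mu(t)$. The set
$$
\Sigma=\{(t,z):\ \mu(t)(\{z\})\ge8\pi\}
$$
is closed in $\mathcal I\times\R^2$, and its time slices $\Sigma(t)$ are finite. Off $\Sigma$, Lemma \ref{lem:reg} bounds $n_k$ locally, and hence also $K*n_k$. Thus $n_k$ converges there locally uniformly to the density $\bar n$ of $\mu$, which solves the equation with $K*\mu$ in place of $\nabla c$.

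Each set $\R^2\setminus\Sigma(t)$ is connected and the complement of $\Sigma$ is open. Hence two points of this complement can be joined in it by a path that is monotone in time, and strictly monotone if their times differ. The strong maximum principle gives:
\begin{equation}\label{eq:pos}
\text{if $\bar n(t_1,\cdot)\not\equiv0$, then $\bar n>0$ off $\Sigma$ for all $t\ge t_1$.}
\end{equation}

\begin{Lem}\label{lem:rigid}
If $t_0\in\mathcal I$ and $\Sigma(t_0)\ne\emptyset$, then $\mu(t_0)=8\pi\sum_{z\in\Sigma(t_0)}\delta_z$.
\end{Lem}
\begin{proof}
After recentering, $t_0=0$ and $m_0:=\mu(0)(\{0\})\ge8\pi$. We must show that $m_0=8\pi$ and $\bar n(0,\cdot)\equiv0$.

\step{Step I: A differential inequality.}
Let $\eta>0$ be a small absolute constant. There are $d,\tau>0$ such that, for $0\le t\le\tau$ and large $k$,
$$
\int_{B_{3d}}n_k\le m_0+\eta,\qquad \int_{B_{3d}\setminus B_{d/2}}n_k\le\eta .
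$$
Let $R\le d/2$ satisfy $R^2(Md^{-2}+A_k)\le\eta$. Put $p=(1-r^2)_+$, $\phi=p^2$, and
$$
X(t)=\max_{|\xi|\le d}\int\phi\Big(\frac{z-\xi}R\Big)n_k(t,z)\,dz-8\pi,\qquad X_*=\max\{0,\,m_0-8\pi-\eta\}.
$$
We claim that $\dot X\ge8R^{-2}X$ at almost every time with $X>X_*$. The function $X$ is Lipschitz, and its derivative can be computed with a maximizer $\xi$ frozen. When $X>X_*$, the maximizer is interior, and the integral of $(1-\phi((z-\xi)/R))n_k$ over $B_{3d}$ is at most $2\eta$. Translate $\xi$ to $0$ and rescale $R$ to $1$. Let $m,I,W$ be the integrals of $n_k$, $r^2n_k$, $r^4n_k$ over $B_1$. Then
$$
X=m-2I+W-8\pi,\qquad W\le I\le2\eta,\qquad \int zp\,n_k=0,\qquad\int_{r>1}r^{-2}n_k\le3\eta .
$$
In particular $|\int_{B_1}zn_k|=|\int_{B_1}r^2zn_k|\le I$.

We apply \eqref{eq:weak} with $\nabla\phi=-4pz$. The Laplacian gives $-8m+16I$. The constant part of $u$ gives zero, and its linear part gives $O(\eta I)$. For $z,z'\in B_1$, \eqref{eq:H} yields
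$$
-H_\phi\ge2(p+p')-2|z+z'|^2=4(1-r^2-r'^2-z\cdot z').
$$
For $r<1\le r'$ we have $|z-z'|\ge r'(1-r)\ge r'p/2$ and $\big|\frac{z-z'}{|z-z'|^2}+\frac{z'}{r'^2}\big|=\frac r{r'|z-z'|}$. Therefore
$$
-H_\phi=4p\,\frac{z\cdot(z-z')}{|z-z'|^2}=-4p\,\frac{z\cdot z'}{r'^2}+O\Big(\frac{r^2}{r'^2}\Big),
$$
and the first term integrates to zero in $z$. Altogether, with an absolute constant $C$,
$$
\dot X\ge-8m+16I+\frac{m^2-2mI}\pi-C\eta I=\frac m\pi(X-W)+16I-C\eta I .
$$
Since $m\le8\pi+X+2I$, we have $mW/\pi\le XW/\pi+8I+C\eta I$. Also $m-W\ge8\pi+X\ge8\pi$. Hence $\dot X\ge8X+(8-C\eta)I\ge8X$, which is the claim.

As $X\le M$ on $[0,\tau]$, it follows that $X(0)\le\max\{X_*,Me^{-8\tau/R^2}\}$. Letting $k\to\infty$ and then $R\to0$ shows that $m_0=8\pi$. Then $X_*=0$, and for small $R$
\begin{equation}\label{eq:flat}
\int_{B_{R/2}}\bar n(0,z)\,dz\le2Me^{-8\tau/R^2}.
\end{equation}

\step{Step II: Absence of diffuse mass.}
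Suppose $\bar n(0,\cdot)\not\equiv0$, so that it is positive by \eqref{eq:pos}. For small $r=|z|>0$ we have $\mu(0)(B(z,r/2))\le1$. By \eqref{eq:weak}, $\mu(t)(B(z,r/4))\le2$ for $|t|\le cr^2$. Lemma \ref{lem:reg} then gives $\bar n\le Cr^{-2}$ and $|K*\mu|\le Cr^{-1}$ in a region $\{|t|\le c_1r^2,\ 0<r\le2r_0\}$. Choose $c_2\ll c_1$ so that $\bar n(-c_2r_0^2,\cdot)>0$ on $\{r=r_0\}$. Apply the Harnack inequality successively to the circles of radii $r_i=2^{-i}r_0$ at the times $-c_2r_i^2$, and finally up to time $0$. Each step loses the same factor, so $\bar n(0,z)\ge c\,r^C$ near the origin. This contradicts \eqref{eq:flat}.
\end{proof}

\subsection{Reduction to three propositions}\label{sec:red}
In the three propositions, $A=1$ and $n$ is a global solution. Given $d>0$, let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on $B_{2d}$ and supported in $B_{3d}$. Given curves $\xi_1,\dots,\xi_N$ on $[t_0,\infty)$, set
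\begin{gather*}
f_j(t,z)=\chi(z)n(t,\xi_j(t)+z),\qquad m_j=\int f_j=8\pi+\ep_j,\qquad I_j=\int r^2f_j,\\
g=\Big(1-\sum_j\chi(\cdot-\xi_j)\Big)n,\qquad P=\big\||K|*g\big\|_\infty,\qquad D(t,z)=\min_j|z-\xi_j(t)|,\\
\Theta(t)=\sup\{n(t,z):\ D(t,z)\ge d\},\qquad \bar\Theta(t)=\sup\{\Theta(s):\ s\ge t_0,\ |s-t|\le1\}.
\end{gather*}
If $N=0$, then $D=\infty$ and $g=n$. In all cases $P\le C\Theta^{1/2}$.

\begin{Prop}\label{prop:A}
There are $N\ge0$ with $8\pi N<M$ and $d_*>0$ with the following property. For every $d\le d_*/10$ there are $t_0$ and $C^1$ curves $\xi_j$ with $|\xi_i-\xi_j|\ge d_*$ for $i\neq j$, such that:
\begin{itemize}
\item[(i)] $\int zf_j=0$; and as $t\to\infty$, $f_j(t)\rightharpoonup8\pi\delta_0$ and $n\to0$ uniformly on $\{D\ge\delta\}$ for each $\delta>0$;
\item[(ii)] $\int_{t_0}^\infty(\bar\Theta+P)\,dt<\infty$;
\item[(iii)] $\|g(t)-(M-8\pi N)\Gamma(t)\|_1\to0$.
\end{itemize}
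\end{Prop}

We fix $\eta>0$ small, then $d$ small, then $t_0$ large, as specified in Section \ref{sec:tail}. Define the core radius $R_j(t)$ by $\int_{r>R_j}f_j=\eta$, and put
$$
\Omega=\Theta+\sum_jR_j^2,\qquad a(t)=\sup_{t_0\le s\le t}e^{s-t}\Omega(s).
$$
Both functions are positive, continuous, and tend to zero.

\begin{Prop}\label{prop:B}
{\rm(i)} For large $t$ one has $f_j\le Car^{-4}$ when $r\ge C\sqrt a$, and
$$
I_j+|\ep_j|+|\dot I_j|\le Ca\log(1/a).
$$
{\rm(ii)} Let $t_k\to\infty$, $\theta_k\to0^+$ and $L_k=\log(1/\theta_k)$. Assume that $a\le C_0\theta_k$ on $[t_k-2,t_k+2]$ and that $I_j(t_k)/(8\pi\theta_kL_k)\to Q$. If $Q=0$, then $R_j(t_k)^2=o(\theta_k)$. If $Q>0$, then
$$
\theta_kf_j(t_k,\sqrt{\theta_k}\,\cdot)\to U_{\sqrt Q}\quad\text{in }L^1\cap L^\infty .
$$
In both cases
\begin{equation}\label{eq:match}
\limsup_{k\to\infty}\big|\theta_k^{-1}f_j(t_k,z)-8Qr^{-4}\big|\le C(C_0)\,r^{-3},\qquad 0<r\le d .
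\end{equation}
\end{Prop}

\begin{Prop}\label{prop:C}
One has $|\xi_i-\xi_j|\to\infty$ for $i\ne j$, the functions $y_j$ and $\dot x_j$ tend to the same finite limit, and $a(t)\le Ct^{-2}$. If $N=0$, then $t^2\|n(t)-M\Gamma(t)\|_\infty\to0$. If $N\ge1$, then \eqref{eq:G} has a unique solution, $J>0$, and
$$
\lim_{t\to\infty}\frac{t^2I_j(t)}{8\pi\log(t^2)}=\frac{\sqrt3\,(M-8\pi N)}{2J}.
$$
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Write $n(t,z)=A\tilde n(At,\sqrt Az)$ to reduce to $A=1$. We have $n=g+\sum_jf_j(\cdot-\xi_j)$. By Proposition \ref{prop:C}, Proposition \ref{prop:B}(ii) applies to any $t_k\to\infty$ with $\theta_k=t_k^{-2}$ and $Q=\sqrt3(M-8\pi N)/(2J)$. Together with Proposition \ref{prop:A}(iii) this gives \eqref{eq:res}, and $\|n\|_\infty\sim8\lambda^{-2}$ if $N\ge1$. The other statements are contained in Proposition \ref{prop:C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
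Suppose first that $T=T(A)<\infty$. By \eqref{eq:weak}, $n(t)$ has a vague limit $\mu_T$ as $t\to T$. Testing with a transported cutoff $\phi((x-Aty)/R,y/R)$ shows that $\sup_{t<T}\int_{r>R}n(t)\to0$ as $R\to\infty$. By recentering and Lemma \ref{lem:reg}, $n$ is bounded outside a large ball. Since $n$ is unbounded, the same lemma shows that $\mu_T$ has an atom of mass at least $8\pi$. Away from such atoms $n$ is locally bounded up to time $T$, so $\mu_T$ has a positive density there by the strong maximum principle. Hence $M>8\pi$.

\step{Case of $M\le8\pi$.}
The solution is global by the above. For $A>0$, Proposition \ref{prop:A} gives $N=0$, and so $\|n(t)\|_\infty\to0$.

\step{Case of $M>8\pi$.}
Let $A\in\mathcal B$ and $A_k\to A$ with $T(A_k)=\infty$. A limit $\mu$ of the corresponding solutions on $(0,\infty)$ equals $n$ for $t<T(A)$. Thus $\mu(T(A))=\mu_T$, which contradicts Lemma \ref{lem:rigid}. So $\mathcal B$ is open, and it contains $0$ by Lemma \ref{lem:known}(a).

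If $A\in\mathcal D$, then $N=0$ and $\|n(t)\|_\infty\to0$. Lemma \ref{lem:small} and continuous dependence show that $\mathcal D$ is open and contains all large $A$. Since $[0,\infty)$ is connected, the complement $\mathcal C$ of $\mathcal B\cup\mathcal D$ is nonempty, and it is compact in $(0,\infty)$. Connectedness also gives $[0,A_-)\subset\mathcal B$ and $(A_+,\infty)\subset\mathcal D$. The rates come from Theorem \ref{thm:1}.
\end{proof}

In particular, solutions with $N\ge1$ exist. Proposition \ref{prop:C} therefore justifies the assertions made about $G$ and $J$ in Section \ref{sec:mech}.

\section{Proof of Proposition \ref{prop:A}}\label{sec:3}

\subsection{Extraction of the bubbles}
Recenter $n$ at arbitrary points $(t_k,z_k)$ with $t_k\to\infty$, and let $\mu$ be a limit on $\mathcal I=\R$. Then $\bar n\equiv0$. Otherwise \eqref{eq:pos} would give $\liminf_kn^\sharp(t_k+t)>0$ for all $t$ in a half-line, contradicting \eqref{eq:mor} and Fatou's lemma. By Lemma \ref{lem:rigid}, $\mu(t)$ is a finite sum of atoms of mass $8\pi$.

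There is $d_*\in(0,1)$ such that distinct atoms of any such $\mu(0)$ are more than $3d_*$ apart. If not, a diagonal sequence would produce an atom of mass at least $16\pi$.

Let $Y(t)$ be a maximal $2d_*$-separated subset of $\{n(t)\ge1\}$. Whenever $n(t_k,z_k)\ge c>0$, the recentered limit has an atom at $(0,0)$. Consequently $n(t,p+\cdot)\rightharpoonup8\pi\delta_0$ in $B_{3d_*}$, uniformly for $p\in Y(t)$. Moreover, such points $z_k$ lie within $2d_*+o(1)$ of $Y(t_k)$, hence within $o(1)$. So $n\to0$ uniformly outside any fixed neighborhood of $Y(t)$.

For $p\in Y(t)$, the map $\xi\mapsto\int(z-\xi)\chi(z-\xi)n(t,z)\,dz$ equals $8\pi(p-\xi)+o(1)$ in $C^1(B(p,3d/2))$. For large $t$ it has exactly one zero there, which is nondegenerate and tends to $p$. These are all the zeros with $\int_{B(\xi,d)}n>4\pi$, and each of them satisfies $\int_{B(\xi,d)}n>7\pi$. By the continuity of $n(t)$ in $L^1$ and the implicit function theorem, they form a fixed number $N$ of $C^1$ curves. This proves (i). Applying \eqref{eq:escape} to $E=\{D(T,\cdot)\le3d\}$ gives $8\pi N<M$.

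\subsection{Motion of the centers}
Let
$$
w_j(t,z)=(u+b)(t,\xi_j+z)-\dot\xi_j-K*f_j(z)
$$
be the external drift seen by the $j$-th bubble. Testing the equation with $(\phi\chi)(z-\xi_j)$ gives
\begin{equation}\label{eq:loc}
\frac d{dt}\int\phi f_j=\int(\Delta\phi+w_j\cdot\nabla\phi)f_j-\frac1{4\pi}\iint H_\phi f_jf_j'+O\big(\Theta\|\phi\|_{C^1(B_{3d})}\big).
\end{equation}
At first the error carries a factor $1+|\dot\xi_j-u(\xi_j)|$. Taking $\phi=x$ and $\phi=y$ shows that this factor is bounded, that $\int w_jf_j=O(\Theta)$, and that
\begin{equation}\label{eq:centers}
m_j\big(\dot\xi_j-u(\xi_j)\big)=\sum_{i\ne j}\mathcal K_{ji}+O(P+\Theta).
\end{equation}
Here $\mathcal K_{ji}=\iint K(\xi_j-\xi_i+z-z')f_jf_i'$. Since the first moments vanish,
\begin{equation}\label{eq:Kij}
\mathcal K_{ji}=-\mathcal K_{ij}=m_im_jK(\xi_j-\xi_i)+O\big((I_i+I_j)|\xi_i-\xi_j|^{-3}\big).
\end{equation}
For large $t$ it follows that $|w_j|\le C(M,d_*)$ on $B_{3d}$. In $B_{2d}$ the field $w_j$ is harmonic and divergence-free. By Taylor's formula and $\int w_jf_j=O(\Theta)$,
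\begin{equation}\label{eq:w}
w_j(z)=w_j(0)+\nabla w_j(0)z+O(r^2)\ \text{ on }B_{3d},\qquad w_j(0)=O(I_j+\Theta).
\end{equation}
The choices $\phi=1$ and $\phi=r^2$ in \eqref{eq:loc} now give
\begin{equation}\label{eq:virial}
\dot\ep_j=O(\Theta),\qquad \dot I_j=-\frac{m_j}{2\pi}\ep_j+2\int z\cdot\nabla w_j(0)z\,f_j+O\Big(\Theta+\int r^3f_j\Big).
\end{equation}
Integrating over $[t-1,t]$, we obtain
\begin{equation}\label{eq:eps}
|\ep_j(t)|+|\dot I_j(t)|\le C\sup_{[t-1,t]}(I_j+\Theta).
\end{equation}

\subsection{Estimate of the dispersed part}
We claim that $\bar\Theta(t)\le Cn^\sharp(t+2)$ for large $t$. Otherwise there are $t_k\to\infty$, $|s_k-t_k|\le1$ and $z_k$ with $D(s_k,z_k)\ge d$ and $n(s_k,z_k)\ge k\,n^\sharp(t_k+2)$. Recenter at $(s_k,z_k)$; then $(0,0)\notin\Sigma$. We may assume $t_k+2-s_k\to\tau\ge1$. Fix a compact set of area $V$ that misses $\Sigma(\tau)$. Harnack chains in the complement of $\Sigma$ bound the recentered solution on this set from below by $c\,n(s_k,z_k)$, at time $t_k+2-s_k$. This is a contradiction. By \eqref{eq:mor}, $\bar\Theta$ is integrable.

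Write $g=\zeta n$. Then
\begin{equation}\label{eq:g}
\begin{gathered}
(\pt+u\cdot\nabla-\Delta)g=-\nabla\cdot h+\sigma,\\
h=gb+2n\nabla\zeta,\qquad \sigma=n\big(\pt\zeta+(u+b)\cdot\nabla\zeta+\Delta\zeta\big).
\end{gathered}
\end{equation}
The field $b$ is bounded on the support of $g$, and $\int g|b|\le\int n\,(|K|*g)\le MP$. Therefore
$$
\|\sigma\|_1+\|h\|_\infty\le C\Theta,\qquad\|h\|_1\le C(P+\Theta),\qquad\|h\|_{6/5}\le\delta P+C_\delta\Theta\quad(\delta>0).
$$
Next, $\||K|*\Gamma(t)\|_\infty\le C\kappa(t)$. For $t\le1$ the left side is $O(t^{-1/2})$. For $t\ge1$, the part $|x|\ge t^{3/2}$ of $K$ contributes $O(t^{-3/2})$. On the other part we use $|K|\le|x|^{-3/4}|y|^{-1/4}$ and $\Gamma\le Ct^{-2}e^{-y^2/4t}$, which give $O(t^{-5/4})$. We also have $\||K|*|F|\|_\infty\le C\|F\|_{3/2}^{1/2}\|F\|_3^{1/2}$, so \eqref{eq:S} gives $\||K|*|S(t)\nabla\cdot h|\|_\infty\le C\kappa(t)\|h\|_{6/5}$. By Duhamel's formula,
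$$
P(t)\le C\kappa(t-t_0)+C\int_{t_0}^t\kappa(t-s)\big(\delta P+C_\delta\Theta\big)(s)\,ds .
$$
Integrating over $[t_0,T]$ with $\delta$ small, and letting $T\to\infty$, proves (ii).

Finally, for $t\ge t_1\ge t_0$,
$$
\|g(t)-S(t-t_1)g(t_1)\|_1\le C\int_{t_1}^t\big(1+(t-s)^{-1/2}\big)(P+\Theta)\,ds .
$$
As $P+\Theta$ is integrable and tends to zero, this is small uniformly in $t$ when $t_1$ is large. By \eqref{eq:Gamma} and dominated convergence, $\|S(t-t_1)g(t_1)-\|g(t_1)\|_1\Gamma(t)\|_1\to0$ as $t\to\infty$. Since $\|g(t_1)\|_1\to M-8\pi N$, (iii) follows. \qed

\section{Proof of Proposition \ref{prop:B}}\label{sec:4}
We drop the index $j$ and use coordinates centered at $\xi_j(t)$. In $B_{2d}$ the function $f$ solves $\mathcal Pf=0$, where
$$
\mathcal P=\pt-\Delta-\frac4r\partial_r-\beta\cdot\nabla-f,\qquad\beta=8\pi K-K*f-w .
$$
We regard $\mathcal P$ as a linear operator. With $\delta=r|\beta|+r^2f$,
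\begin{equation}\label{eq:power}
\mathcal Pr^{-p}=\big(p(4-p)+O(\delta)\big)r^{-p-2},\qquad 2\le p\le5 .
\end{equation}

\subsection{Estimate of the tail}\label{sec:tail}
Fix $t_1$ and let $\alpha(t)=a(t_1)e^{t_1-t}$, so that $\alpha\ge a\ge\Omega$ on $[t_0,t_1]$. Consider
$$
\mathcal N=\{(t,z):\ t\le t_1,\ \Lambda\sqrt{\alpha(t)}\le r\le d\}.
$$
If $\Lambda$ is large, independently of $t_1$, then $\mathcal N$ has no points with $t\le t_0+1$. So its parabolic boundary consists of the two lateral parts only.

\step{Step I: A first bound.}
Around a point of $\mathcal N$, a backward cylinder of radius $r/4$ moving with the flow carries mass at most $\eta$ at each time. Lemma \ref{lem:reg} gives $f\le C(M)r^{-2}$ and $|b|\le C(M)r^{-1}$ on a smaller cylinder. The interior $L^1$--$L^\infty$ estimate improves this to $f\le C(M)\eta r^{-2}$. Splitting $f$ at the core radius, we find
$$
\delta\le C(M)(\eta+\Lambda^{-1})+|\ep|+C(M,d_*)d\quad\text{in }\mathcal N .
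$$
We choose $\eta,d,t_0,\Lambda$, in this order, so that $\delta+r^2$ is below a small absolute constant in $\mathcal N$. By \eqref{eq:power}, $\alpha^{3/4}r^{-7/2}$ is then a supersolution. On the inner boundary $f\le Cr^{-2}$, and on the outer boundary $f\le\Theta\le\alpha$. Hence
\begin{equation}\label{eq:72}
f\le C\alpha^{3/4}r^{-7/2}\quad\text{in }\mathcal N .
\end{equation}

\step{Step II: The sharp bound.}
By \eqref{eq:72}, $\int rf\le C\sqrt\alpha$ and $I\le C\alpha^{3/4}$. So $|\ep|\le C\alpha^{3/4}$ by \eqref{eq:eps}. Splitting the convolution at $|z'|=r/2$ gives $|K*f-mK|\le C\sqrt\alpha\,r^{-2}$ for $2\Lambda\sqrt\alpha\le r\le d$. In this region, therefore,
\begin{equation}\label{eq:delta}
\delta\le C(r+\sqrt\alpha/r).
\end{equation}
Define
$$
\Psi_\pm=r^{-4}\pm C_1\big(r^{-3}-\sqrt\alpha\,r^{-5}\big).
$$
The number $p(4-p)$ equals $3,0,-5$ for $p=3,4,5$. So for $C_1$ large, \eqref{eq:power} and \eqref{eq:delta} give $\pm\mathcal P(\alpha\Psi_\pm)\ge0$; the time derivative of $\alpha$ only adds $O(r^2)$ to $\delta$. We now enlarge $\Lambda$ so that \eqref{eq:delta} and $\Psi_+\ge\frac12r^{-4}$ hold in $\mathcal N$. Comparison gives $f\le C\alpha r^{-4}$ there. At $t=t_1$ this is the pointwise bound in (i), since $f\le\Theta\le a$ for $r\ge d$. It implies
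\begin{equation}\label{eq:mom}
\int r^\gamma f\le C_\gamma a^{\gamma/2}\quad(0<\gamma<2),\qquad I\le Ca\log\frac1a,\qquad\int r^3f\le Ca .
\end{equation}
With \eqref{eq:eps}, this proves (i).

\subsection{The profile of the core}\label{sec:core}
Assume the hypotheses of (ii), and write $\theta=\theta_k$, $L=L_k$. Let $s_k\in[t_k-1,t_k]$ be arbitrary and
$$
v_k(\tau,z)=\theta f(s_k+\theta\tau,\sqrt\theta z).
$$
On compact sets, $v_k$ differs from a solution with amplitude $\theta$ by a translation of size $O(\sqrt\theta)$. So Section \ref{sec:lim} provides a limit $\mu(\tau)$, $\tau\in\R$. By (i), $v_k\le Cr^{-4}$ for $r\ge C$. Hence $\mu(\tau)$ has mass $8\pi$ and center of mass $0$. We use the convention $U_0=8\pi\delta_0$.

\begin{Lem}\label{lem:core}
There is $\ell\ge0$ such that $\mu(\tau)=U_\ell$ for all $\tau\in\R$.
\end{Lem}
\begin{proof}
Let $\phi$ be smooth, equal to $r^2$ on $B_1$, positive elsewhere and constant outside $B_2$. Let $\phi_R=R^2\phi(\cdot/R)$. On $B_R$ we have $\Delta\phi_R=4$ and $H_{\phi_R}=2$, and $4m-m^2/2\pi$ vanishes at $m=8\pi$. Passing to the limit in \eqref{eq:weak}, we see that $\int\phi_R\,d\mu(\tau)$ has Lipschitz constant $O(R^{-2})$. If $\Sigma\ne\emptyset$, then $\mu(\tau)=8\pi\delta_0$ at one time. Letting $R\to\infty$, we get the same at all times.

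Suppose $\Sigma=\emptyset$. Then $\mu=v$ is a smooth positive solution with $A=0$, and $v\le Cr^{-4}$ for $r\ge C$. This decay justifies the usual identity for the free energy,
$$
\mathcal F[v]=\int v\log v+\frac1{4\pi}\iint\log|z-z'|\,vv',\qquad\frac d{d\tau}\mathcal F[v]=-\int v\,|\nabla\log v-K*v|^2 .
$$
At mass $8\pi$, $\mathcal F$ is scale invariant. The core radius $R(\tau)$ of $v$ is positive and bounded. Choose $\tau_i\to-\infty$ with $\sup_{\tau\le\tau_i}R(\tau)\le2R(\tau_i)$, and set
$$
\tilde v_i(\tau,z)=R(\tau_i)^2\,v\big(\tau_i+R(\tau_i)^2\tau,\,R(\tau_i)z\big).
$$
The bound for $\delta$ in Step I applies to $\tilde v_i$, with $w=0$ and $\ep=0$, for $r\ge2\Lambda$ and $\tau\le0$. On $\{2\Lambda\le r\le\varrho,\ -T\le\tau\le0\}$ we compare $\tilde v_i$ with the supersolution
$$
Cr^{-7/2}+\big(C_i\varrho^{-2}+Ce^{-(\tau+T)/\varrho^2}\big)r^{-2},
$$
where $C_i$ comes from the decay of $v$, and $C$ does not depend on $i$. Let $T\to\infty$ and then $\varrho\to\infty$. We get $\tilde v_i\le Cr^{-7/2}$ for $r\ge2\Lambda$ and $\tau\le0$, uniformly in $i$.

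A limit of $\tilde v_i(0)$ thus has mass $8\pi$, center of mass $0$, and mass at least $\eta$ in $\{r\ge1\}$. So it has no atom of mass $8\pi$. By Section \ref{sec:lim}, $\tilde v_i$ converges locally smoothly on some interval $[-\tau_*,0]$ to a positive solution $\tilde v$, and the free energies converge. By monotonicity, $\mathcal F[v(\tau)]$ has the finite limit $\mathcal F[\tilde v(0)]$ as $\tau\to-\infty$. Hence the dissipation of $\tilde v_i$ on $[-\tau_*,0]$ tends to zero, and $\nabla\log\tilde v=K*\tilde v$. By Lemma \ref{lem:known}(b), $\tilde v(0)$ is a bubble. By Lemma \ref{lem:known}(c), the limit of $\mathcal F[v]$ at $-\infty$ is then the minimum of $\mathcal F$. So $\mathcal F[v]$ is constant, $v$ has no dissipation, and $v=U_\ell$ for some $\ell>0$.
\end{proof}

\subsection{The size of the core}\label{sec:volterra}
We now prove that
\begin{equation}\label{eq:ell}
\ell^2=\lim_{k\to\infty}\frac{I(s_k)}{8\pi\theta L}.
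\end{equation}
For $\theta\le s\le1$ let
$$
\gamma=e^{-r^2/4s},\qquad\phi=4s(1-\gamma),\qquad Z(s,t)=\int\phi f(t).
$$
Then $\nabla\phi=2\gamma z$ and $\Delta\phi-\partial_s\phi=8\gamma-4$. Define also
$$
\Pi(z,z')=\frac{(xy'-yx')^2}{|z-z'|^2}\le\min(r,r')^2,\qquad q(t)=\frac1{4\pi}\iint\Pi\,ff' .
$$
By \eqref{eq:mom}, $0\le q\le C\theta$.

For a general radial function $\varphi$ with $\nabla\varphi=p(r^2)z$, let $\mathcal R[p]=H_\varphi-p(r^2)-p(r'^2)+p(0)$. This is linear in $p$ and symmetric in $(z,z')$. For $r'\le r$,
$$
\mathcal R[p]=p(0)-p(r'^2)+\frac{(z-z')\cdot z'}{|z-z'|^2}\big(p(r^2)-p(r'^2)\big),\qquad\text{so}\qquad|\mathcal R[p]|\le3rr'\operatorname{Lip}(p|_{[0,r^2]}).
$$
For $p(\varsigma)=\varsigma$, formula \eqref{eq:H} and $(r^2-r'^2)^2=(|z+z'|^2-4\Pi)|z-z'|^2$ give $\mathcal R[p]=z\cdot z'-2\Pi$. Apply the bound to $p(\varsigma)=2e^{-\varsigma/4s}+\varsigma/2s$, whose derivative is $O(s^{-5/4}\varsigma^{1/4})$. We obtain
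$$
H_\phi=2\gamma+2\gamma'-2+\frac\Pi s-\frac{z\cdot z'}{2s}+O\big(s^{-5/4}rr'(r+r')^{1/2}\big).
$$
Insert this in \eqref{eq:loc}. The terms $2\gamma+2\gamma'-2$ contribute $-\frac m{8\pi}\int(8\gamma-4)f$, which cancels $\int(8\gamma-4)f$ up to $O(|\ep|)$. The term $z\cdot z'$ integrates to zero. The drift contributes $O(I+\Theta)$ by \eqref{eq:w}. Using (i) and \eqref{eq:mom}, we arrive at the transport equation
\begin{equation}\label{eq:Z}
(\pt-\partial_s)Z=-\frac{q(t)}s+O\big((\theta/s)^{5/4}+\theta L\big).
\end{equation}
Integrate it along the characteristic from $(\theta+1/L,\,t-1/L)$ to $(\theta,t)$. Since $0\le Z(\theta,t)\le4m\theta$,
\begin{equation}\label{eq:volterra}
\int_0^{1/L}\frac{q(t-\sigma)}{\theta+\sigma}\,d\sigma=\Phi(t)+O(\theta),\qquad\Phi(t):=Z(\theta+1/L,\,t-1/L).
\end{equation}
As $0\le\partial_sZ\le Z/s\le I/s$, \eqref{eq:Z} gives $|\dot\Phi|\le C\theta L^2$. Hence $\Phi(t)=\Phi(s_k)+O(\theta)$ for $|t-s_k|\le L^{-2}$. Also $0\le r^2-\phi\le\min(r^2,r^4/s)$, so (i) gives $\Phi(s_k)=I(s_k)+O(\theta\log L)$. Lemma \ref{lem:vol}, applied to $\tau\mapsto q(s_k+\theta\tau)/\theta$, now yields for each fixed $h\ge e$
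\begin{equation}\label{eq:avg}
\limsup_{k\to\infty}\Big|\frac1h\int_{-h}^0\frac{q(s_k+\theta\tau)}\theta\,d\tau-\frac{I(s_k)}{\theta L}\Big|\le\frac C{\log h}.
\end{equation}

On the other hand, the angular mean of $\Pi$ is $\frac12\min(r,r')^2$. By Lemma \ref{lem:core} and the tail bound, for each $\tau$,
$$
\frac{q(s_k+\theta\tau)}\theta\to\frac1{8\pi}\iint\min(r,r')^2\,U_\ell U_\ell'=\frac1{8\pi}\int_0^\infty\Big(\frac{8\pi\ell^2}{\ell^2+\varsigma}\Big)^2d\varsigma=8\pi\ell^2 .
$$
For $\ell=0$ this follows from $\Pi\le rr'$. Letting $h\to\infty$ in \eqref{eq:avg} proves \eqref{eq:ell}. With $s_k=t_k$ we obtain the first two assertions of (ii).

\subsection{Matching with the exterior}
It remains to prove \eqref{eq:match}. By (i), $I(t)/(8\pi\theta L)=Q+O(t_k-t)+o(1)$ on $[t_k-1,t_k]$. The sequence $s_k$ above was arbitrary, and $v_k$ converges locally uniformly away from the origin. So for each fixed large $\Lambda$,
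$$
\theta^{-1}r^4f=8Q+O(t_k-t+\Lambda^{-2})+o(1)\qquad\text{for }r=\Lambda\sqrt\theta,\quad t_k-1\le t\le t_k,
$$
uniformly. Define $\Psi_\pm$ with the constant $\alpha=C_0\theta$, for which \eqref{eq:delta} still holds. On $\{\Lambda\sqrt\theta\le r\le d,\ t_k-1\le t\le t_k\}$ compare $f/\theta$ with
$$
8Q\Psi_\pm\pm C_2(t_k-t+\Lambda^{-1})\Psi_+\pm C_3r^{-2}.
$$
For $C_2$ large these functions enclose $f/\theta$ on the inner boundary and, by (i), at the initial time. For $C_3\gg C_2$ they do so on the outer boundary, and they are a supersolution and a subsolution because $\mathcal Pr^{-2}\ge3r^{-4}$. The constants do not depend on $\Lambda$. Put $t=t_k$, let $k\to\infty$ and then $\Lambda\to\infty$. This gives \eqref{eq:match}. \qed

\section{Proof of Proposition \ref{prop:C}}\label{sec:5}

\subsection{Separation of the bubbles}
We first show that $a$ is integrable. Call $s\ge t_0$ a peak time if $\Omega(s')\le e^{|s'-s|}\Omega(s)$ for all $s'\ge t_0$. Then $a\le e^2\Omega(s)$ within distance $2$ of $s$.

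At peak times $\Omega\le C\bar\Theta$. Otherwise there are peak times $s_k\to\infty$ with $\bar\Theta(s_k)=o(\theta_k)$, where $\theta_k=\Omega(s_k)$. Then $R_j(s_k)^2\ge c\theta_k$ for some $j$, so $Q>0$ in Proposition \ref{prop:B}(ii). By \eqref{eq:match}, $f_j(s_k,z)\ge c\theta_k$ at some fixed $z\ne0$. The Harnack inequality in an annulus around $\xi_j$ gives $\Theta(s_k+1)\ge c\theta_k$, a contradiction.

For given $t$, a maximizer $s$ of $e^{-|s-t|}\Omega(s)$ is a peak time. Hence
$$
a(t)\le Ce^{-|s-t|}\bar\Theta(s)\le C\int_{t_0}^\infty e^{-|s'-t|}\bar\Theta(s')\,ds' .
$$
So $a$ is integrable, and by Proposition \ref{prop:B}(i) so is each $I_j^2$.

Let $E=\sum_jm_jy_j^2$ and $\vartheta_{ij}=|y_i-y_j|/|\xi_i-\xi_j|$. By \eqref{eq:centers}, \eqref{eq:Kij} and \eqref{eq:virial},
$$
\dot E\le\sum_{i<j}\big(-c\,\vartheta_{ij}^2+C\vartheta_{ij}(I_i+I_j)\big)+C(1+E)(P+\Theta).
$$
Therefore $E$ is bounded and $\vartheta_{ij}^2$ is integrable. The same computation shows that $\sum_jm_j\varphi(y_j)$ has an integrable derivative for each $\varphi\in C^2(\R)$. So $\sum_j\delta_{y_j(t)}$ converges weakly, and by continuity each $y_j$ converges.

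Suppose that two or more centers stay at bounded distance along $t_k\to\infty$, and take a maximal such group along a subsequence. The velocities are bounded. After a translation, the curves $\xi_j(t_k+\cdot)$ of the group converge to a solution on $\R$ of
$$
\dot\xi_j=u(\xi_j)+8\pi\sum_{i\ne j}K(\xi_j-\xi_i).
$$
Since $\vartheta_{ij}^2$ is integrable, all heights coincide in this limit. Then the shear does not act on the differences, and $\sum|\xi_i-\xi_j|^2$ decreases at a constant rate for all time. This is impossible. So $|\xi_i-\xi_j|\to\infty$, and \eqref{eq:centers} gives $\dot\xi_j-u(\xi_j)\to0$.

\subsection{The exterior problem}
\begin{Lem}\label{lem:ext}
Let $Q,\rho\ge0$. Let $F$ solve $\pt F=\mathcal LF$ on $\R\times(\R^2\setminus\{0\})$. Assume that, uniformly in $t$, $F$ is bounded on $\{r\ge d\}$, $F=8Qr^{-4}+O(r^{-3})$ on $\{r\le d\}$, and $F\to\rho$ as $r\to\infty$. If $Q=0$, then $F=\rho$. If $Q>0$, then \eqref{eq:G} has a unique solution $G$, one has $J>0$, and $F=\rho+8QG$.
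\end{Lem}
\begin{proof}
\underline{\bf Step I: Uniqueness.}
Let $Q=\rho=0$ and $F_*=\sup_{t\in\R,\,r\ge d}F\ge0$. As $d$ is small, $F_*+\delta e^{-t}r^{-7/2}$ is a supersolution in $\{r\le d\}$ for each $\delta>0$. It dominates $F$ near $r=0$, on $r=d$, and at very negative times. So $F\le F_*$ everywhere. If $F_*>0$, a limit of time translates of $F$ attains the value $F_*$. It is then constant at that time by the strong maximum principle, which contradicts the decay at infinity. Thus $F\le0$, and likewise $F\ge0$.

For general $Q,\rho$ we apply this to differences of solutions, in particular to $F(t+s)-F(t)$. All assertions follow, except $J>0$. The maximum principle also gives $G>0$.

\step{Step II: Positivity of the flux.}
The field $-\nabla G+(u+8\pi K)G$ is divergence-free away from $0$, and $J$ is its flux. For a regular value $l>0$, the set $\{G>l\}\cup\{0\}$ is a bounded neighborhood of $0$. Computing the flux through its boundary gives
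$$
J=\int_{\{G=l\}}|\nabla G|\,d\ell-8\pi l .
$$
Suppose $J\le0$. By the coarea formula, $\int_{\{l<G<2l\}}|\nabla G|^2\le12\pi l^2$ for all $l>0$. Let $v=\varphi(G/l)$, where $0\le\varphi\le1$ is smooth, vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. Then $v\in C_c^\infty(\R^2)$, $v=1$ near $0$, and
$$
u\cdot\nabla v-\Delta v=-8\pi\nabla\cdot(Kv)-8\pi\delta_0-l^{-2}\varphi''(G/l)|\nabla G|^2 .
$$
Lemma \ref{lem:level} applies to $v-S(t)v$ with a constant independent of $l$, and $S(t)v\to0$ uniformly as $t\to\infty$. So $|\{G\ge2l\}|$ stays bounded as $l\to0$. This contradicts $G>0$.
\end{proof}

\subsection{The equation for the scale}\label{sec:ode}
Let $t_k\to\infty$, $\theta=\theta_k\to0$ and $T_k\le t_k/2$ be such that $\Omega\le C_0\theta$ for $|t-t_k|\le T_k$. We consider two situations, and define $\rho$ in each:
\begin{itemize}
\item[(a)] $\theta T_k^2\to\infty$, and $\rho=0$;
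\item[(b)] $\theta=t_k^{-2}$, $T_k=t_k/2$, and $\rho=\sqrt3\,(M-8\pi N)/(2\pi)$.
\end{itemize}
Let $L=\log(1/\theta)$. In both cases $T_k\gg L$, so $a\le C\theta$ for $|t-t_k|\le2L$. All times below satisfy $|t-t_k|\le L$.

\step{Step I: The far field.}
Let $g_{\rm lin}(t)=S(t-t_k+T_k)g(t_k-T_k)$. We claim that
\begin{equation}\label{eq:far}
|g-g_{\rm lin}|(t,z)\le\theta\big(\varpi(D(t,z))+o(1)\big),
\end{equation}
where $\varpi$ is a fixed function that vanishes at infinity, and $o(1)\to0$ uniformly as $k\to\infty$. Indeed, for $|t-t_k|\le T_k$ the sources in \eqref{eq:g} satisfy
$$
\|h\|_3+\|\sigma\|_1\le C\theta,\qquad|h|+|\sigma|\le C\theta\big(\sqrt\theta+(1+D)^{-1}\big).
$$
By the first bound, the part $t-s\ge T_0$ of Duhamel's integral is $O(\theta T_0^{-1/6})$. For $t-s\le T_0$ the kernel is a Gaussian of bounded width, centered on the backward trajectory of $u$ through $z$. Since $\dot\xi_j-u(\xi_j)$ is bounded, this trajectory is far from all centers when $D(t,z)$ is large. The second bound then gives \eqref{eq:far}.

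In case (a), $\|g_{\rm lin}\|_\infty\le CT_k^{-2}=o(\theta)$. In case (b), Proposition \ref{prop:A}(iii) and \eqref{eq:S} give
\begin{equation}\label{eq:glin}
\|g_{\rm lin}(t)-(M-8\pi N)\Gamma(t)\|_\infty=o(\theta).
\end{equation}
Since $x_j=O(t)$ and $y_j=O(1)$, in both cases $g_{\rm lin}(t,\xi_j(t)+z)/\theta\to\rho$ locally uniformly in $z$.

\step{Step II: A corrected virial identity.}
Fix $j$ and drop it from $f,m,\ep,I,w$. The quadratic term in \eqref{eq:virial} is only known to be $O(\theta L)$, and we must remove it. Let
$$
p_t(z)=z\cdot\Big(\nabla u+8\pi\sum_{i\ne j}\nabla K(\xi_j-\xi_i)\Big)z .
$$
This is a harmonic quadratic polynomial whose coefficients are bounded and Lipschitz in $t$. By Proposition \ref{prop:B}(i) and $P\le C\sqrt\theta$, we have $z\cdot\nabla w(0)z=p_t(z)+O(\sqrt\theta\,r^2)$. So \eqref{eq:virial} and \eqref{eq:mom} give
$$
\dot I=-4\ep+2\int p_tf+O(\theta).
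$$
For $\phi=r^2p_t$ we have $\Delta\phi=12p_t$ and $H_\phi(z,0)=4p_t(z)$. By homogeneity, $H_\phi=4p_t+4p_t'+O(rr')$. Hence \eqref{eq:loc} and \eqref{eq:mom} give
$$
\frac d{dt}\int r^2p_tf=\Big(12-\frac{2m}\pi\Big)\int p_tf+O(\theta)=-4\int p_tf+O(\theta).
$$
The quantity $\tilde I=I+\frac12\int r^2p_tf$ thus satisfies
\begin{equation}\label{eq:cv}
\tilde I=I+O(\theta)=O(\theta L),\qquad\frac{d\tilde I}{dt}=-4\ep+O(\theta),\qquad\dot\ep=O(\theta).
\end{equation}
Integrating over intervals of length $\sqrt L$ shows that $\ep=O(\theta\sqrt L)$. In particular $I/(\theta L)$ varies by $o(1)$ over bounded time intervals.

\step{Step III: The exchange of mass.}
Let $|s_k-t_k|\le L/2$ and $I(s_k)/(8\pi\theta L)\to Q$. By Proposition \ref{prop:B}(i) and $\Theta\le C_0\theta$, a subsequence of
$$
\theta^{-1}n\big(s_k+t,\ \xi_j(s_k+t)+z\big)
$$
converges locally uniformly on $\R\times(\R^2\setminus\{0\})$ to some $F$. The other bubbles recede and $\dot\xi_j-u(\xi_j)\to0$, so $\pt F=\mathcal LF$. By \eqref{eq:match} and Steps I and II, Lemma \ref{lem:ext} applies. Thus $F=\rho+8QG$, and
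\begin{equation}\label{eq:flux}
\frac{\dot\ep(s_k)}\theta\to\int\big(\Delta\chi+(u+8\pi K)\cdot\nabla\chi\big)F=8\pi\rho-8JQ .
\end{equation}
If \eqref{eq:G} had no solution, Lemma \ref{lem:ext} would force $Q=0$ for all such sequences. In that event we read $QG$ and $JQ$ as $0$; it is excluded below.

\step{Step IV: The limit equation.}
In the slow time $\tau=(t-t_k)/\sqrt L$, put $Q_k=\tilde I/(8\pi\theta L)$ and $E_k=\ep/(\theta\sqrt L)$. These functions are uniformly bounded and Lipschitz for $|\tau|\le\sqrt L/2$. By \eqref{eq:cv} and \eqref{eq:flux}, any limit is a bounded solution on $\R$ of
$$
\frac{dQ}{d\tau}=-\frac E{2\pi},\qquad\frac{dE}{d\tau}=8\pi\rho-8JQ,\qquad\text{that is,}\qquad\frac{d^2Q}{d\tau^2}=\frac4\pi(JQ-\pi\rho).
$$
In case (a), $Q\ge0$ is convex and bounded, hence constant, and $JQ=0$ gives $Q\equiv0$. In case (b) we have $\rho>0$, so $Q\not\equiv0$. Then $G$ exists, $J>0$, and the only bounded solution is $Q\equiv\pi\rho/J$.

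\subsection{Closing the argument}
Suppose that $s_k^2\Omega(s_k)\to\infty$ for some $s_k\to\infty$. Let $t_k$ maximize $(s_k/2-|t-s_k|)^2\Omega(t)$ over $|t-s_k|\le s_k/2$, and set
$$
\theta_k=\Omega(t_k),\qquad T_k=\tfrac12\big(s_k/2-|t_k-s_k|\big).
$$
This is situation (a) with $C_0=4$. So $Q=0$ for every bubble, and $R_j(t_k)^2=o(\theta_k)$ by Proposition \ref{prop:B}(ii). Also $F=0$ in Step III, which together with \eqref{eq:far} gives $\Theta(t_k)=o(\theta_k)$. This contradicts $\Omega(t_k)=\theta_k$. Hence $\Omega\le Ct^{-2}$, and then $a\le Ct^{-2}$.

Situation (b) is therefore available for every sequence $t_k\to\infty$. If $N=0$, \eqref{eq:far} and \eqref{eq:glin} give $t^2\|n-M\Gamma\|_\infty\to0$. If $N\ge1$, Step IV gives
$$
\frac{t^2I_j(t)}{8\pi\log(t^2)}\to\frac{\pi\rho}J=\frac{\sqrt3\,(M-8\pi N)}{2J}.
$$
This proves Proposition \ref{prop:C}. \qed

\appendix
\section{Some useful lemmas}\label{app}
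First we state the published results that were used.

\begin{Lem}\label{lem:known}
{\rm(a)} {\rm(\cite{Wei})} If $A=0$, $0\le n_{\rm in}\in L^1(\R^2)$ and $M>8\pi$, the mild solution of \eqref{eq:main} is not global.

{\rm(b)} {\rm(\cite{CL})} Every smooth, positive, integrable solution of $-\Delta\log v=v$ on $\R^2$ is a translate of some $U_\lambda$.

{\rm(c)} {\rm(\cite{CaL,Be})} If $v\ge0$, $\int v=8\pi$, and $v\log v$ and $v\log(1+r)$ are integrable, then $\mathcal F[v]\ge\mathcal F[U_1]$.
\end{Lem}

Next we prove the regularity criterion, by a blow-up argument and the monotonicity formula of \cite{Wei}.

\begin{proof}[Proof of Lemma \ref{lem:reg}]
Take $R=1$ and $\delta<8\pi$. If the lemma fails, there are solutions $n_k$ for which the maximum of $(1-\max(r,|t|^{1/2}))^2n_k$ over the cylinder tends to infinity. Translate a maximum point to $(0,0)$ and rescale so that $n_k(0,0)=1$. Then $n_k\le4$ on backward cylinders that exhaust $(-\infty,0]\times\R^2$, and the rescaled flow tends to zero locally uniformly. The mass outside $B_\varrho$ contributes $O(M/\varrho)$ to $K*n_k$ in $B_{\varrho/2}$. By interior estimates we obtain a bounded solution $v$ with $A=0$ on $(-\infty,0]$, such that $v(0,0)=1$ and $\|v(t)\|_1\le8\pi-\delta$.

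Let $s=1-t$ and $\phi=s^{-1}e^{-r^2/4s}$. Then $\pt\phi+\Delta\phi=0$, and \eqref{eq:H} gives $-H_\phi\le(\phi+\phi')/4s$. By \eqref{eq:weak},
$$
\frac d{dt}\int\phi v\le\frac{8\pi-\delta}{8\pi s}\int\phi v .
$$
Hence $\int e^{-r^2/4}v(0)\le8\pi s^{-\delta/8\pi}$ for all $s\ge1$. So $v(0)=0$, a contradiction.
\end{proof}

Finally we invert the Volterra equation \eqref{eq:volterra}.

\begin{Lem}\label{lem:vol}
Let $L$ be large and $T=e^L/L$. Let $p$ be measurable with $|p|\le C_0$ on $[-2T,0]$. Suppose that for some constant $\Phi$,
$$
\Big|\int_0^T\frac{p(t-\sigma)}{1+\sigma}\,d\sigma-\Phi\Big|\le C_0\qquad\text{for }-T/L\le t\le0 .
$$
Then $\bar p(h)=\frac1h\int_{-h}^0p$ satisfies
$$
\Big|\bar p(h)-\frac\Phi L\Big|\le CC_0\Big(\frac1{\log h}+\frac{\log L}L\Big),\qquad e\le h\le T/L .
$$
\end{Lem}
\begin{proof}
We may take $C_0=1$. Let $p_h(t)=\frac1h\int_{t-h}^tp$. Averaging the hypothesis over $t\in[-h,0]$ gives
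$$
\int_0^T\frac{p_h(-\sigma)}{1+\sigma}\,d\sigma=\Phi+O(1).
$$
For $\sigma\le h$ we have $p_h(-\sigma)=\bar p(h)+O(\sigma/h)$, so this range contributes $\bar p(h)\log h+O(1)$. The function $p_h-p$ has a primitive of size $O(h)$. Two integrations by parts therefore give
$$
\int_h^T\frac{p_h(-\sigma)}{1+\sigma}\,d\sigma=\int_h^T\frac{p(-\sigma)}\sigma\,d\sigma+O(1)=\int_h^T\frac{\bar p(\sigma)}\sigma\,d\sigma+O(1).
$$
Set $e(h)=\big(\Phi-\int_h^T\bar p(\sigma)\,d\sigma/\sigma\big)/\log h$. We have shown that $\bar p(h)=e(h)+O(1/\log h)$. Consequently
$$
\frac{de}{d\log h}=\frac{\bar p(h)-e(h)}{\log h}=O\big((\log h)^{-2}\big),
$$
and $e(h)=e(T/L)+O(1/\log h)$. Since $|\Phi|\le CL$, we have $e(T/L)=\Phi/L+O(L^{-1}\log L)$.
\end{proof}

\end{document}
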